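# Analytic Completeness of Finite Group Actions on Polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the complexity of the existence problem for finite transformation groups of compact polyhedra. For every nontrivial finite group $G$ and every $d\ge 6$, it is $\Sigma^1_1$-complete to decide whether $G$ acts effectively by homeomorphisms on a given finite $d$-dimensional simplicial complex. The same holds for the existence of any nontrivial periodic homeomorphism. Thus, neither symmetry nor asymmetry is semi-decidable, and no arithmetical criterion characterizes either. Moreover, some finite complex has an involution, but none that is Hölder continuous or computable. The proof encodes infinite branches of trees in the knotting of a fixed set near a single point.

## 1 Introduction

Which spaces admit an action of a given finite group is a basic question about transformation groups. There are obstructions, such as those of Smith theory [5], and there are closed manifolds without any nontrivial periodic homeomorphism [9]. There are also converse theorems that construct actions when suitable obstructions vanish [1,18]. Between the two lie the *wild* actions, which preserve no triangulation [3]. On 3-manifolds they do not affect the existence question, because every continuous action of a finite group is a limit of smooth ones [22]. For general polyhedra, this leaves the question whether the existence of an action always has a finite certificate, or at least a characterization by effective obstructions.

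This paper gives a negative answer of the strongest possible kind. An action is specified by countably much data, so its existence is a $\Sigma^1_1$ (effectively analytic) statement. It is shown that this upper bound is *exact*. Although the input is a finite simplicial complex, the problem is as hard as deciding whether a computable, infinitely branching tree has an infinite branch. It remains undecidable with an oracle for all true sentences of first-order arithmetic.

The difficulty already arises when an action is to be extended from the boundary of a product $\Lambda\times[0,\infty)$, subject to freely permuting some given discs. The fixed set then has to avoid these discs. By Smith theory, this forces an element of a certain module to be infinitely divisible. Conversely, each division can be realized by a pair of handles, and infinitely many such pairs leave the product unchanged. The successive divisions correspond to the successive nodes of a branch.

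**Contributions.** First, a divisibility obstruction for arbitrary continuous actions is proved and matched by an infinite handle construction. This shows that extending an action from a compact subpolyhedron of one fixed noncompact manifold is $\Sigma^1_1$-complete (Section 3). Second, the existence problem for actions on finite complexes is shown to be $\Sigma^1_1$-complete for every nontrivial finite group (Section 4). Third, it is deduced that the symmetries of a finite complex may all lack a hyperarithmetical modulus of continuity (Section 4.2).

**Related Work.** Homeomorphism of manifolds [19,12], piecewise linear embeddability [20] and extendability of maps [8] are undecidable. Those proofs reduce from the word problem or from Hilbert's tenth problem, so their lower bounds do not exceed the halting problem. Descriptive set theory gives complexity results for classification problems whose inputs are infinite objects, such as noncompact manifolds [2,17]. Here the input is finite.

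Knotted fixed sets of codimension two go back to Giffen [13]. The obstruction below is a twisted variant of Stallings' theorem [26], which Freedman, Krushkal and Teichner [11] used to prevent a curve from bounding a disc in a complement. The handle construction is a geometric form of the killing of relatively perfect subgroups in homology localization [6]. Feferman [10] related divisibility in abelian $p$-groups to the analytical hierarchy. The finite presentation uses a variant of Higman's rope trick [15], and rigid decorations were used by de Groot [14].

## 2 Actions on Polyhedra and Their Complexity

This section defines the decision problems (Section 2.1), gives their upper bound (Section 2.2) and states the classical theorems on which the lower bound relies (Section 2.3).

### 2.1 The Decision Problems

A *complex* is a finite abstract simplicial complex. It is identified with its geometric realization, whose vertices are the standard basis vectors of a Euclidean space. An *effective action* of a finite group $G$ on a space $K$ is an injective homomorphism $G\to\operatorname{Homeo}(K)$. No regularity beyond continuity is assumed. A complex is *symmetric* if it has a periodic homeomorphism other than the identity, and *asymmetric* otherwise. Piecewise linear is abbreviated PL.

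**Trees.** A set $P\subseteq\mathbb N$ is $\Sigma^1_1$ if it has the form $\{k:\exists\mu\in\mathbb N^{\mathbb N}\ R(k,\mu)\}$ with $R$ arithmetical. It is $\Pi^1_1$ if its complement is $\Sigma^1_1$. Completeness refers to computable many-one reductions, and a $\Sigma^1_1$-complete set is not $\Pi^1_1$. By Kleene's normal form theorem [23], there is a uniformly computable sequence of nonempty trees $T_k\subseteq\mathbb N^{<\mathbb N}$ such that

$$\{k: T_k\text{ has an infinite branch}\}$$

is $\Sigma^1_1$-complete. Such a sequence is fixed throughout.

### 2.2 Moduli of Continuity

A map $f:K\to K$ has *modulus* $\mu\in\mathbb N^{\mathbb N}$ if $|a-b|<2^{-\mu(n)}$ implies $|f(a)-f(b)|\le 2^{-n}$. The maps with a given modulus form a compact space, in which the violation of a group law is an open condition. Hence, fixing the modulus makes the problem arithmetical.

**Lemma 1 (Fixed Modulus).** *The statement that $G$ acts effectively on $K$ by maps with modulus $\mu$ is $\Sigma^0_2$ relative to $\mu$, uniformly in the finite group $G$ and the complex $K$.*

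The proof is in Appendix C. Every action has some modulus, so the existence of an effective action is $\Sigma^1_1$, and so is symmetry.

### 2.3 Classical Tools

Write $H_c^*$ for sheaf cohomology with compact supports.

**(S) Smith–Floyd inequality** [5, Chapter III]. Let $p$ be prime and let $f$ be a homeomorphism of a finite-dimensional locally compact metrizable space $X$ with $f^p=\mathrm{id}$. Then

$$\sum_i\dim H_c^i(\operatorname{Fix}f;\mathbb F_p)\le\sum_i\dim H_c^i(X;\mathbb F_p).$$

**(N) Newman's theorem** [21]. A periodic homeomorphism of a connected manifold that fixes a nonempty open set pointwise is the identity. Attaching an external collar shows that it suffices to fix a nonempty open subset of the boundary pointwise.

**(C) Open collar theorem** [25]. Let $X$ be a connected noncompact PL manifold of dimension at least 5 with compact boundary, such that $\partial X\to X$ is a homotopy equivalence. Suppose that $X$ is exhausted by compact sets whose complements are connected and have fundamental groups mapping isomorphically to $\pi_1X$. Then there is a PL homeomorphism $X\to\partial X\times[0,\infty)$ that is the identity on the boundary.

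**(U) Unknotting theorem** [16, Chapter X]. Two proper PL embeddings of a finite disjoint union of 2-discs in a connected PL manifold of dimension at least 6 that are homotopic relative to their boundary are PL ambient isotopic, keeping the boundary of the manifold fixed.

## 3 From Trees to Group Actions

Fix a nontrivial finite group $G$, an element $g\in G$ of prime order $p$, the subgroup $C=\langle g\rangle$ and a dimension $d\ge6$. This section turns the trees $T_k$ into elements of one finitely presented group (Section 3.1) and then into extension problems on one manifold (Section 3.2). These are solvable exactly when the tree has an infinite branch (Section 3.3).

### 3.1 Trees in a Finitely Presented Group

**The Tree Module.** Let $\Theta$ be the disjoint union of the trees $T_k$, with a path of $p$ new ancestors added to the root $r_k$ of each $T_k$. Let $M$ be the $\mathbb F_p$-vector space with basis $\Theta$. Define a linear map $x:M\to M$ by sending each node to its parent, and each node without a parent to $0$. Put

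$$y=x^p,\qquad v_k=yr_k.$$

Thus $v_k$ is the node without a parent in the $k$-th component of $\Theta$.

The map $x$ is locally nilpotent. So an infinite cyclic group $\langle t\rangle$ acts on $M$ with $t$ acting as $1+x$, and $s=t^p$ acts as $1+y$. With the convention $[a,b]=aba^{-1}b^{-1}$, the group $M\rtimes\langle t\rangle$ satisfies $[s,w]=yw$ for all $w\in M$.

**Lemma 2 (Branches).**

1. *If $T_k$ has an infinite branch, there are $w_0=v_k$, $w_1=r_k$, $w_2,\ldots$ in $M$ with $w_{i-1}=[s,w_i]$ for all $i\ge1$.*
2. *If $v_k$ lies in a subspace $D\subseteq M$ with $yD=D$, then $T_k$ has an infinite branch.*

The module has to be placed in a finitely presented group. An arbitrary embedding could create new divisions. The next proposition gives an embedding for which the module can be recovered from the normal closure of $s$.

**Proposition 3 (Finite Presentation).** *There is a finitely presented group $\Gamma\supseteq M\rtimes\langle t\rangle$, in which words for the nodes of $\Theta$ are computable, with the following property. The normal closure $N$ of $s$ in $\Gamma$ has a homomorphism*

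$$\varphi:N\to M\rtimes\langle s\rangle$$

*such that $\varphi(v_k)=v_k$ for all $k$.*

Note that $v_k=[s,r_k]$ does lie in $N$. Lemma 2 is proved in Appendix C and Proposition 3 in Appendix A.

### 3.2 The Manifold and Its Discs

**The Boundary.** Let $\Pi=\Gamma^{G/C}\rtimes G$, where $G$ permutes the coordinates. This group is finitely presented. Identify $\Gamma$ with the coordinate of the coset $C$. Then $t$ commutes with $g$, so $m=tg$ satisfies $m^p=s$.

Take a closed connected smooth spin $(d-1)$-manifold with fundamental group $\Pi$, for example the boundary of a spin 2-handlebody. Remove an open tubular neighborhood of a circle representing $m$. The result $E$ has fundamental group $\Pi$ and boundary $S^1\times S^{d-3}$, where $S^1$ represents $m$. Triangulate $E$.

Let $\hat E\to E$ be the $G$-cover given by $\Pi\to G$. Its boundary components are indexed by $G/C$, and each is a $p$-fold cover of $\partial E$. Fill each of them with $D^2\times S^{d-3}$ to obtain a closed orientable PL manifold $\Lambda$. The deck action extends to a PL action of $G$ on $\Lambda$ by rotating the factors $D^2$.

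The filling indexed by $hC$ kills the copy of $s$ in the coordinate $hC$. Therefore

$$\pi_1\Lambda=(\Gamma/N)^{G/C}.$$

The fixed set $\Lambda^g$ is a union of core spheres $0\times S^{d-3}$, and it includes the one indexed by $C$. Hence, projection to the coordinate $C$ induces a homomorphism

$$\kappa:\pi_1(\Lambda\setminus\Lambda^g)\to\Gamma,\qquad 
\kappa\bigl(\ker(\pi_1(\Lambda\setminus\Lambda^g)\to\pi_1\Lambda)\bigr)\subseteq N. \tag{1}$$

Put $Y=\Lambda\times[0,\infty)$ and identify $\Lambda$ with $\partial Y$. None of this depends on $k$.

**The Discs.** Fix a based loop $\lambda$ in $\hat E$ representing $s$, together with a null-homotopy of $\lambda$ in $\Lambda$. Given $k$, choose the following.

1. A based loop $\beta$ in $\hat E$ representing $r_k$.
2. An embedded circle $\gamma$ in the interior of $\hat E$ with pairwise disjoint $G$-translates, and a homotopy $\eta$ in $\hat E$ from $\gamma$ to the loop $[\lambda,\beta]$. Following $\eta$, contracting $\lambda$ and cancelling $\beta\beta^{-1}$ gives a map $\delta:D^2\to\Lambda$ with boundary $\gamma$.
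3. Disjoint proper PL embeddings $\iota_h:D^2\to\Lambda\times[0,1)$ for $h\in G$, together with homotopies from $\iota_h$ to $h\delta$ relative to the boundary.

These exist by general position. All maps and homotopies can be taken to be PL with rational vertices. They are then finite data with decidable defining conditions, so they can be computed from $k$ by enumeration.

The compact polyhedron

$$A_k=\Lambda\cup\bigcup_{h\in G}\iota_h(D^2)\subseteq Y$$

carries a PL action of $G$, given on the discs by $h'\iota_h(z)=\iota_{h'h}(z)$. This action is free on the discs.

### 3.3 Obstruction and Realization

The fixed set of an extension to $Y$ can be wild. Nevertheless, Smith theory controls the mod $p$ homology of its complement, even in the universal cover. The following lemma converts this control into divisibility.

**Lemma 4 (Divisibility).** *Let $X_0\subseteq X$ be connected manifolds with $H_*(X,X_0;\mathbb F_p)=0$, and let $\psi:\pi_1X_0\to M\rtimes\langle s\rangle$ be a homomorphism. Suppose that $\ell\in\pi_1X_0$ is trivial in $\pi_1X$ and that $\psi(\ell)=v\in M$. Then $v$ lies in a subspace $D\subseteq M$ with $yD=D$.*

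**Theorem 5 (Obstruction).** *Let $f$ be a homeomorphism of $Y$ with $f^p=\mathrm{id}$ and $\operatorname{Fix}f\cap A_k=\Lambda^g$. Then $T_k$ has an infinite branch.*

Observe that $f$ need not agree with $g$ on $A_k$. Only its fixed points there are prescribed, which is important in Section 4.

**Theorem 6 (Realization).** *If $T_k$ has an infinite branch, then the action of $G$ on $A_k$ extends to a PL action on $Y$.*

For the realization, 2-handles are attached along the translates of $\gamma$. This provides freely permuted discs, but changes the manifold. The relation $w_0=[s,w_1]$ allows them to be cancelled homologically by 3-handles, at the price of new 2-handles along $w_1$. A branch allows this to continue forever, so every handle is eventually cancelled, and the union is a product again. The full proofs of all three statements are in Appendix B.

**Corollary 7 (Extension Problem).** *It is $\Sigma^1_1$-complete to decide whether a PL action of $G$ on a compact subpolyhedron of $Y$, given by rational data, extends to an action on $Y$ by homeomorphisms.*

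Hardness follows from Theorems 5 and 6. The upper bound follows as in Lemma 1 on the one-point compactification of $Y$, since fixing the added point and agreeing with the given action are closed conditions.

## 4 Analytic Completeness of Symmetry

The main result removes the prescribed partial action from Corollary 7. Its input is just a complex.

**Theorem 8 (Analytic Completeness).** *Let $G$ be a nontrivial finite group and $d\ge6$. The set of $d$-dimensional complexes on which $G$ acts effectively is $\Sigma^1_1$-complete. The set of symmetric $d$-dimensional complexes is $\Sigma^1_1$-complete as well.*

The partial action is encoded in the topology of a complex (Section 4.1), after which the results of Section 3 apply (Section 4.2).

### 4.1 Rigid Decorations

Let $L$ be $\Lambda\times[0,1]$ with a cone attached to $\Lambda\times1$, and call the apex $\infty$. Then $L$ is the one-point compactification of $Y$.

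Triangulate $L$ with $A_k$ as a subcomplex on which $G$ acts simplicially. To do so, take a common subdivision of the $G$-translates of a triangulation of $A_k$, and extend it over $L$. After two further barycentric subdivisions, the action on $A_k$ is *regular* [7, Section III.1]:

- An element that preserves a simplex fixes it pointwise.
- If both $a_0,\ldots,a_j$ and $h_0a_0,\ldots,h_ja_j$ span simplices, with $h_i\in G$, then some $h\in G$ satisfies $ha_i=h_ia_i$ for all $i$.

Let $A'$ consist of $\infty$ and the simplices of $A_k$ of dimension at most $d-2$, with $G$ fixing $\infty$. There are arbitrarily large connected simple cubic graphs without nontrivial automorphisms [4]. Choose one for each orbit of simplices of $A'$, and let $R_\sigma$ be a separate copy for each simplex $\sigma$ in that orbit. Make the choice so that the numbers

$$n(\sigma)=b_1(R_\sigma)+b_1(\operatorname{lk}_L\sigma)$$

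are distinct for distinct orbits and exceed $2$ and all Betti numbers of $\Lambda$. Attach the joins along $\sigma$ to form

$$K_k=L\cup\bigcup_{\sigma\in A'}\sigma*R_\sigma .$$

This complex has dimension $d$ and is computable from $k$.

**Proposition 9 (Rigidity).** *Every homeomorphism of $K_k$ preserves $Y$ and $A_k$. There is a homomorphism $\alpha:\operatorname{Homeo}(K_k)\to G$ such that:*

1. *$f(\sigma)=\alpha(f)\sigma$ for every homeomorphism $f$ and every simplex $\sigma$ of $A_k$.*
2. *If $f$ is periodic, then $f$ and $\alpha(f)$ have the same fixed points in $A_k$.*
3. *The kernel of $\alpha$ is torsion-free.*

The proof is in Appendix C.

### 4.2 Proof of Analytic Completeness

Both sets in Theorem 8 are $\Sigma^1_1$ by Lemma 1.

Suppose that $T_k$ has an infinite branch. By Theorem 6, the action on $A_k$ extends to $Y$, and hence to its one-point compactification $L$. It extends over the joins by identifying $R_\sigma$ with $R_{h\sigma}$. So $G$ acts effectively on $K_k$.

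Conversely, suppose that $G$ acts effectively on $K_k$. By Proposition 9(3), the composite $G\to\operatorname{Homeo}(K_k)\to G$ is injective, hence bijective. So there is a homeomorphism $f$ of order $p$ with $\alpha(f)=g$. It preserves $Y$, and $\operatorname{Fix}f\cap A_k=\Lambda^g$ by Proposition 9(2). By Theorem 5, the tree $T_k$ has an infinite branch. Thus $k\mapsto K_k$ is the required reduction.

For the second claim take $G=\mathbb Z/2$. By Proposition 9(3), every nontrivial periodic homeomorphism of $K_k$ then has order 2. So $K_k$ is symmetric exactly when $G$ acts effectively on it. ∎

In particular, no arithmetical condition on a complex is equivalent to symmetry. Since neither symmetry nor asymmetry is semi-decidable, incompleteness occurs on both sides.

**Corollary 10.** *For every sound, computably axiomatized theory that can express symmetry of complexes, there is a symmetric complex whose symmetry it does not prove and an asymmetric complex whose asymmetry it does not prove.*

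The gap between Lemma 1 and Theorem 8 also has a geometric consequence.

**Corollary 11.** *For every $d\ge6$, there is a $d$-dimensional complex that has a nontrivial involution, but no nontrivial periodic homeomorphism with a hyperarithmetical modulus. In particular, it has none that is PL, Hölder continuous or computable.*

*Proof.* Take $G=\mathbb Z/2$. Let $P$ be the set of $k$ for which $K_k$ has a nontrivial periodic homeomorphism with a hyperarithmetical modulus. By a theorem of Kleene [23], existential quantification over hyperarithmetical functions preserves $\Pi^1_1$. So $P$ is $\Pi^1_1$ by Lemma 1. It is contained in the $\Sigma^1_1$-complete set of $k$ for which $K_k$ has a nontrivial involution, so the inclusion is proper. ∎

## 5 Conclusion

The existence problem for finite group actions on compact polyhedra has the largest complexity that its definition allows. It cannot be reduced to a search for simplicial actions, nor to any arithmetical family of obstructions. The actions responsible for this are PL away from a single point.

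Two cases are not settled here. The first concerns complexes of dimension 3, 4 and 5, since the handle attachments and the unknotting of the discs use $d\ge6$. The second concerns closed manifolds, since the construction needs a cone point whose link has a large fundamental group.

## A Construction of the Group

*Proof of Proposition 3.* The module is first embedded in a finitely generated group, and then in a finitely presented one.

**Finite generation.** Let $(\theta_i)_{i\in\mathbb Z}$ be a computable enumeration of $\Theta$. Consider the $\mathbb F_p[t^{\pm1}]$-module

$$V=M\oplus\bigoplus_{i\in\mathbb Z}\mathbb F_p[t^{\pm1}]\,e_i .$$

Define module automorphisms $a,c$ that are the identity on $M$ by $ae_i=e_{i+1}$ and $ce_i=e_i+\theta_i$. With $F(a,c)$ the free group, put

$$B=V\rtimes\bigl(F(a,c)\times\langle t\rangle\bigr).$$

This group is generated by $e_0,a,c,t$, now written $b_1,\ldots,b_4$. Words for the nodes are computable, since $\theta_i=ce_i-e_i$. The word problem of $B$ is solvable, because $V$ and the actions on it are computable. By Higman's theorem that finitely generated recursively presented groups embed in finitely presented groups [15], $B$ is a subgroup of a finitely presented group $H$.

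**Finite presentation.** Define

$$\Gamma=\bigl\langle H,\ b_1',\ldots,b_4',\ u\ \bigm|\ [b_i,b_j']=1,\ \ ub_iu^{-1}=b_ib_i'\quad(1\le i,j\le4)\bigr\rangle .$$

If $r(b)=1$ is a relation of $B$, then

$$1=u\,r(b)\,u^{-1}=r(bb')=r(b)\,r(b')=r(b').$$

So adding the relations of a copy $B'$ of $B$ on the generators $b_i'$ does not change $\Gamma$. Hence $\Gamma$ is the HNN extension of $H*_B(B\times B')$ in which $u$ conjugates $B$ to the diagonal of $B\times B'$. In particular, $B'$ embeds in $\Gamma$. From now on, $V$, $M$, $t$ and $s$ denote their copies in $B'$.

**The homomorphism.** Let $J$ be the normal closure of $B'$, so that $N\subseteq J$. The quotient $\Gamma/J=\langle H,u\mid[u,B]=1\rangle$ is an HNN extension of $H$, so $H$ injects into it. Thus $J\cap H=1$ and $J\cap(B\times B')=B'$.

Regard $\Gamma$ as the fundamental group of a graph of groups with vertex groups $H$ and $B\times B'$. All edge stabilizers of its Bass–Serre tree are conjugate to $B\subseteq H$. So $J$ acts on this tree with trivial edge stabilizers. By [24], $J$ is the free product of a free group and one vertex stabilizer for each $J$-orbit of vertices. One of these factors can be chosen to be $B'$, the stabilizer in $J$ of the vertex $z$ of $B\times B'$. Let $\rho:J\to B'$ be the retraction that kills the other factors.

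A conjugate $wsw^{-1}$ with $w\in\Gamma$ fixes $wz$. If $wz\notin Jz$, then $wsw^{-1}$ is conjugate in $J$ into another factor, so $\rho$ kills it. Otherwise $w\in J\,(B\times B')$, and $\rho(wsw^{-1})$ is a conjugate of $s$ in $B'$. Since $V\rtimes\langle s\rangle$ is normal in $B'$, it follows that $\rho(N)\subseteq V\rtimes\langle s\rangle$.

The projection $V\to M$ commutes with $s$, so it induces a homomorphism $V\rtimes\langle s\rangle\to M\rtimes\langle s\rangle$. Let $\varphi$ be its composite with $\rho|_N$. Both maps fix $v_k$. ∎

## B Proofs of Obstruction and Realization

*Proof of Lemma 4.* The hypothesis gives $H^*(X,X_0;\mathbb Z/p^n)=0$ for all $n$, by induction on $n$. So every homomorphism $\pi_1X_0\to\mathbb Z/p^n$ extends uniquely to $\pi_1X$. Consequently, the exponent of $s$ in $\psi$ extends to a homomorphism $\chi:\pi_1X\to\mathbb Z_p$ to the $p$-adic integers.

Let $\mathcal O=\mathbb F_p[[y]]$. Since $(1+y)^{p^n}=1+y^{p^n}$, the formula $\omega\mapsto(1+y)^{\chi(\omega)}$ defines a homomorphism $\pi_1X\to\mathcal O^\times$. It makes $\mathcal O$ a local coefficient system on $X$ whose reduction modulo $y$ is the constant system $\mathbb F_p$. The exact sequence

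$$H_2(X,X_0;\mathcal O)\xrightarrow{\ y\ }H_2(X,X_0;\mathcal O)\to H_2(X,X_0;\mathbb F_p)=0$$

shows that multiplication by $y$ is onto on $H_2(X,X_0;\mathcal O)$.

As $y$ acts locally nilpotently, $M$ is an $\mathcal O$-module. The $M$-component of $\psi$ is a crossed homomorphism for the action of $\pi_1X_0$ on $M$ through $\mathcal O^\times$. It represents a class in $H^1(X_0;M)$, and evaluating this class gives an $\mathcal O$-linear map

$$e:H_1(X_0;\mathcal O)\to M .$$

Since $\chi(\ell)=0$, the loop $\ell$ defines a class $[\ell]\in H_1(X_0;\mathcal O)$, and $e[\ell]=v$. This class vanishes in $H_1(X;\mathcal O)$, because $\ell$ is null-homotopic in $X$. So it lies in the image of the connecting map $\partial$. Then $D=e(\partial H_2(X,X_0;\mathcal O))$ contains $v$ and satisfies $yD=D$. ∎

*Proof of Theorem 5.* Let $\tilde Y=\tilde\Lambda\times[0,\infty)$ be the universal cover and let $\tilde F\subseteq\tilde Y$ be the preimage of $\operatorname{Fix}f$. All coefficients are $\mathbb F_p$.

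Every point of $\tilde F$ is fixed by a unique lift $\tilde f$ of $f$. Such a lift satisfies $\tilde f^p=\mathrm{id}$, since $\tilde f^p$ is a deck transformation with a fixed point. The set $\operatorname{Fix}\tilde f$ is open in $\tilde F$. Indeed, if $z'\in\tilde F$ is near $z\in\operatorname{Fix}\tilde f$, then $z'$ and $\tilde fz'$ lie in the same fiber and are both near $z$, so they are equal. Thus $\tilde F$ is the topological disjoint union of the sets $\operatorname{Fix}\tilde f$.

Because of the factor $[0,\infty)$, the groups $H_c^*(\tilde Y)$ vanish. By (S), so do the groups $H_c^*(\operatorname{Fix}\tilde f)$, and hence their direct sum $H_c^*(\tilde F)$. The exact sequence of a closed subset gives $H_c^*(X)=0$ for $X=\tilde Y\setminus\tilde F$.

The space $X$ is an orientable manifold whose boundary $X_0$ is the preimage of $\Lambda\setminus\Lambda^g$. Poincaré–Lefschetz duality yields

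$$H_i(X,X_0)\cong H_c^{d-i}(X)=0\qquad\text{for all }i.$$

The manifold $X_0$ is connected, since $\Lambda^g$ has codimension two. Hence $X$ is connected as well.

The group $\pi_1X_0$ is the kernel of $\pi_1(\Lambda\setminus\Lambda^g)\to\pi_1\Lambda$. By (1), the composite $\psi=\varphi\circ\kappa$ is defined on it. The loop $[\lambda,\beta]$ is null-homotopic in $\Lambda$, so it lifts to an element $\ell\in\pi_1X_0$, and

$$\psi(\ell)=\varphi([s,r_k])=v_k .$$

This loop is freely homotopic in $\hat E$ to $\gamma$. The circle $\gamma$ bounds the disc $\iota_1(D^2)$, which contains no fixed point of $f$. So $\ell$ is trivial in $\pi_1X$. Lemma 4 and Lemma 2(2) now give an infinite branch of $T_k$. ∎

*Proof of Theorem 6.* Take $w_0,w_1,\ldots$ from Lemma 2(1). Each $w_i=[s,w_{i+1}]$ lies in $N$. Put $\beta_0=\gamma$ and $\beta_1=\beta$, and for $i\ge2$ let $\beta_i$ be a based loop in $\hat E$ representing $w_i$. For $i\ge1$, choose a free homotopy $\eta_i$ in $\hat E$ from $\beta_{i-1}$ to $[\lambda,\beta_i]$, with $\eta_1=\eta$.

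**Step 1: Handles.** Starting from $E\times[0,1]$, attach 2-handles $P_i$ and 3-handles $Q_i$ in the order $P_0,P_1,Q_1,P_2,Q_2,\ldots$. Each is attached in the interior of the current upper boundary and is followed by a collar. Their attaching maps have the following homotopy classes.

- The handle $P_i$ is attached along the projection of $\beta_i$. The $G$-cover extends over it, and its lifted core gives a null-homotopy $D_i$ of $\beta_i$.
- The null-homotopy $D_i$ induces one of $[\lambda,\beta_i]$. Together with $\eta_i$ and $D_{i-1}$, this forms a map of $S^2$ to the $G$-cover. The handle $Q_i$ is attached along its projection.

These attachments are possible. Seen from its upper boundary, every finite stage has only handles of index at least $d-3\ge3$. So maps of $S^1$ and $S^2$ can be homotoped into the upper boundary. There they can be made embeddings, since $d-1\ge5$. Frame each 2-handle so that the spin structure extends. It extends over 3-handles automatically. The normal bundle of each attaching 2-sphere then has rank at least 3 and vanishing second Stiefel–Whitney class, so it is trivial. The handles are attached smoothly, and the triangulation is extended at every stage.

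Let $W$ be the union of all stages and $\hat W$ its $G$-cover. The side boundary of $\hat W$ is $\partial\hat E\times[0,\infty)$. Gluing along it gives

$$Y'=\hat W\cup\bigl((\Lambda\setminus\operatorname{int}\hat E)\times[0,\infty)\bigr).$$

This is a PL manifold with a PL action of $G$, and its boundary is the $G$-manifold $\Lambda$.

**Step 2: The inclusion $\Lambda\to Y'$ is a homotopy equivalence.** Up to homotopy, $Y'$ arises from $\Lambda$ by attaching the free $G$-orbits of cells given by the $P_i$ and $Q_i$. All translates of the $\beta_i$ are null-homotopic in $\Lambda$, since $w_i\in N$. So $\pi_1\Lambda\to\pi_1Y'$ is an isomorphism.

Consider the relative cellular chain complex of the universal covers. The boundary of a lift of $Q_i$ consists of one lift of $P_{i-1}$ and two lifts of $P_i$ with opposite signs. The latter two coincide, because $\lambda$, $\beta_i$ and their translates are null-homotopic in $\Lambda$. So, up to sign, the boundary operator maps the lifts of $Q_i$ bijectively to the lifts of $P_{i-1}$, for every $i\ge1$. The complex is therefore acyclic, and Whitehead's theorem applies.

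**Step 3: The manifold $Y'$ is a product.** Let $Y_j\subseteq Y'$ be a finite stage, $\Lambda_j$ its upper boundary and $Z_j$ the closure of its complement. The map $\pi_1\Lambda_j\to\pi_1Y_j$ is an isomorphism, because the dual handles have index at least 3. The map $\pi_1Y_j\to\pi_1Y'$ is an isomorphism as in Step 2.

The connected manifold $Z_j$ is built from $\Lambda_j$ by 2-handles and 3-handles, so $\pi_1\Lambda_j\to\pi_1Z_j$ is onto. It follows that $\pi_1Z_j\to\pi_1Y'$ is an isomorphism. By (C), there is a PL homeomorphism $\Phi:Y'\to Y$ that is the identity on $\Lambda$.

**Step 4: The discs match.** By general position, the projection of $D_0$ is homotopic relative to its boundary to a proper PL embedding in $W$. Its lifts are disjoint proper embeddings $j_h=hj_1:D^2\to Y'$ with boundaries $h\gamma$.

Because of $Q_1$, the disc $j_1$ is homotopic relative to its boundary to $\eta$ followed by the null-homotopy of $[\lambda,\beta]$ that contracts $\beta$. The disc $\delta$ instead uses the null-homotopy that contracts $\lambda$. Both null-homotopies factor through a single map $D^2\vee D^2\to Y'$ extending $\lambda\vee\beta$. Since $D^2\vee D^2$ is contractible, they are homotopic relative to the boundary.

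Thus $j_h\simeq h\delta$ in $Y'$ relative to the boundary. As $\Phi$ is the identity on $\Lambda$, this gives $\Phi j_h\simeq h\delta\simeq\iota_h$ in $Y$. By (U), $\Phi$ can be changed by an isotopy fixing $\Lambda$ so that $\Phi j_h=\iota_h$ for all $h$. Transporting the action from $Y'$ to $Y$ along $\Phi$ gives the required extension. ∎

## C Additional Proofs

*Proof of Lemma 1.* Let $K_{\mathbb Q}$ be the set of rational points of $K$. The space $K^{G\times K_{\mathbb Q}}$ is effectively compact. Its points that satisfy the modulus inequalities on $K_{\mathbb Q}$ are exactly the restrictions of families $(f_h)_{h\in G}$ of self-maps of $K$ with modulus $\mu$. These maps are computable from their restrictions and $\mu$.

Fix $r\in\mathbb N$ and points $a_h\in K_{\mathbb Q}$ for $h\ne1$. Together with the modulus inequalities, the conditions

$$f_1=\mathrm{id},\qquad f_hf_{h'}=f_{hh'},\qquad |f_h(a_h)-a_h|\ge2^{-r}\quad(h\ne1)$$

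define a set that is effectively closed relative to $\mu$. If it is empty, its complement has a finite subcover by basic open sets, which a search finds. So its nonemptiness is $\Pi^0_1$ relative to $\mu$. An effective action with modulus $\mu$ exists exactly when this set is nonempty for some $r$ and $(a_h)$. ∎

*Proof of Lemma 2.* For (1), let $w_i$ with $i\ge1$ be the node of the branch at depth $(i-1)p$ in $T_k$.

For (2), choose $u_0=v_k,u_1,u_2,\ldots$ in $D$ with $u_i=yu_{i+1}$. Every node in the support of $u_i$ is the $p$-th ancestor of some node in the support of $u_{i+1}$. Starting at $v_k$ and choosing such nodes repeatedly gives an infinite branch of $T_k$. ∎

*Proof of Proposition 9.* Label each point of $K_k$ by the largest rank of its local homology groups. Homeomorphisms preserve labels. On an open simplex, the label is the largest reduced Betti number of the link, where an empty link gives label 1.

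For $\sigma\in A'$, the link in $K_k$ consists of $\operatorname{lk}_L\sigma$, a disjoint copy of $R_\sigma$, and contractible joins attached along simplices of $\operatorname{lk}_L\sigma$. So it is homotopy equivalent to $\operatorname{lk}_L\sigma\sqcup R_\sigma$. Since $\operatorname{lk}_L\sigma$ is a ball, a sphere or a copy of $\Lambda$, the label is $n(\sigma)$. The other points of $L$ have label at most 1. In $(\sigma*R_\sigma)\setminus\sigma$, the open joins of $\sigma$ with vertices have label 2, the open joins with edges have label 1, and all remaining points have label 0.

Hence a homeomorphism $f$ permutes the simplices of $A'$ within their $G$-orbits. The components of $K_k\setminus A'$ are $L\setminus A'$, with frontier $A'$, and the sets $(\sigma*R_\sigma)\setminus\sigma$, with frontier $\sigma$. So $f$ preserves $L$, $Y$, $\partial Y=\Lambda$ and $A_k$. It also permutes the open top simplices of $\Lambda$, which are the components of $\Lambda\setminus A'$. Thus $f$ induces a simplicial automorphism $\bar f$ of $A_k$ that keeps every vertex in its orbit.

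*(1)* By regularity, $\bar f$ agrees with some $h\in G$ on one top simplex of $\Lambda$. Agreement propagates across faces of codimension one, so it holds on the whole connected manifold $\Lambda$. Then $\bar f$ maps $\iota_{h'}(D^2)$ to $\iota_{hh'}(D^2)$, since each disc is determined by its boundary. Each orbit meets each disc at most once, so $\bar f=h$ on $A_k$. As $G$ acts effectively on $\Lambda$, setting $\alpha(f)=h$ defines a homomorphism.

*(2)* Let $f$ be periodic and let $\sigma$ be a simplex of $A_k$. If $\alpha(f)\sigma\ne\sigma$, then neither map has a fixed point in the interior of $\sigma$. Otherwise $\alpha(f)$ fixes $\sigma$ pointwise, so $f$ preserves every face of $\sigma$. By (N) and induction on the dimension of the faces, $f$ fixes $\sigma$ pointwise.

*(3)* Let $f$ be periodic with $\alpha(f)=1$. By (2), it is the identity on $A_k\supseteq\partial Y$. By (N), it is the identity on $Y$, and hence on $L$.

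The map $f$ also preserves each join $\sigma*R_\sigma$. By the labels, it permutes the joins of $\sigma$ with vertices and with edges, respecting incidence. Since $R_\sigma$ has no nontrivial automorphism, each of these simplices is preserved. For a vertex $a$ of $R_\sigma$, the facet $\sigma$ of $\sigma*a$ is fixed pointwise, so $f$ is the identity on $\sigma*a$ by (N). For an edge $e$ containing $a$, the same argument applies to the facet $\sigma*a$ of $\sigma*e$. Hence $f=\mathrm{id}$. ∎
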